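\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{question}[theorem]{Question}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\subheading}[1]{\medskip\noindent{\bf #1}\par\smallskip}

\begin{document}

\title[Denjoy--Carleman local rings]{Noetherian and non-Noetherian\\ Denjoy--Carleman local rings}
\author{Claude}
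\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B_n$ be the ring of germs at $0\in\R^n$ of a quasianalytic Denjoy--Carleman class that is closed under differentiation and is larger than the analytic class. It is an old question whether $B_n$ is Noetherian for $n\ge2$. We show that the answer depends on the class.

By comparing $B_2$ with the intersection domain $A:=\mathcal Q(B_2)\cap\R[[x,y]]$, we prove that $B_2$ is Noetherian if and only if the weight sequence satisfies an explicit growth condition. The classical classes of Denjoy satisfy it. On the other hand, every class as above contains a class for which $B_n$ is not Noetherian for any $n\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

The convergent power series form a Noetherian ring between a real polynomial ring and its completion at the origin. Analysis supplies many larger rings in the same interval, made of smooth germs that are determined by their Taylor series. We consider the following question about them.

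\begin{question}\label{mainQ}
Is the ring of germs at $0\in\R^n$ of a quasianalytic Denjoy--Carleman class Noetherian when $n\ge2$?
\end{question}

The usual proof for convergent series rests on Weierstrass division. Childress \cite{Ch} showed in 1976 that this theorem fails in every such class other than the analytic one. Weierstrass preparation fails too \cite{ABBNZ}, \cite{PR}, although resolution of singularities holds \cite{BM}. Question~\ref{mainQ} is recorded in \cite{BM} and in the survey of Thilliez \cite{T2}. To our knowledge it has not been answered for any non-analytic class.

Our approach comes from work of Heinzer, Rotthaus and Wiegand \cite{HRW}. They study a subring $B$ of a completion by comparing it with the \emph{intersection domain} $A$, which consists of the elements of the completion that lie in the field of fractions $\mathcal Q(B)$. For their rings, the Noetherian property is a flatness condition and the equality $B=A$ is a weak flatness condition. For certain subrings of $k[[x,y]]$ the two conditions coincide, and both say that principal ideals are closed \cite[Theorem~4.2]{HRW}. We carry this criterion over to rings of germs, and then determine exactly when it holds.

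\begin{setting}\label{set}
Let $1\le\mu_0\le\mu_1\le\cdots$ be an unbounded sequence of real numbers. Put $M_0:=1$ and $M_k:=\mu_0\cdots\mu_{k-1}$. Assume that
\[
\sup_k\ \mu_k^{1/(k+1)}<\infty\qquad\text{and}\qquad\sum_{k\ge0}\frac1{(k+1)\mu_k}=\infty .
\]
Let $B_n$ be the ring of germs at $0\in\R^n$ of real smooth functions $u$ for which there are constants $C,R$ and a neighborhood of $0$ on which
\[
|\partial^\alpha u|\le C R^{|\alpha|}\,\alpha!\,M_{|\alpha|}\qquad\text{for all }\alpha .
\]
Write $\widehat u$ for the Taylor series of $u$ at $0$. For $s\ge1$, let $N(s)$ be the number of indices $k$ with $\mu_k\le s$.
\end{setting}

These are the standard hypotheses. The first displayed condition makes the class closed under differentiation, the second makes it quasianalytic, and unboundedness excludes the analytic class. We identify $u$ with $\widehat u$ when convenient, and set
\[
B:=B_2\ \subseteq\ A:=\mathcal Q(B)\cap\R[[x,y]].
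\]

\begin{definition}\label{steady}
The sequence $M=(M_k)$ is \emph{steady} if for every $\gamma\in(0,1)$ there is $C>1$ such that
\[
N(Cs)\ \ge\ \exp(s^\gamma)\,N(s)\qquad\text{for all sufficiently large }s .
\]
\end{definition}

Thus $M$ is steady if $\mu_k$ always needs a very long time to grow by a large factor. Our main result is the following.

\begin{theorem}\label{main}
In Setting~\ref{set}, the following are equivalent:
\begin{enumerate}
\item $B_2$ is Noetherian.
\item $B=A$.
\item For every integer $a\ge2$, the ideal $(x^2+y^{2a})B$ is contracted from $\R[[x,y]]$.
\item $M$ is steady.
\end{enumerate}
If these conditions fail, then $B_n$ is not Noetherian for any $n\ge2$.
\end{theorem}

Both cases occur. The sequence $\mu_k=\log(k+e)$ is steady, and it ceases to be steady if each term is rounded down to a factorial. So Question~\ref{mainQ} has a negative answer in every dimension $n\ge2$, and in dimension two it is decided for every class. We do not decide it for steady $M$ and $n\ge3$.

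The closest earlier results concern division. Chaumat and Chollet \cite{CC} proved that division by a hyperbolic polynomial stays within the class. Belotto da Silva, Biborski and Bierstone \cite{BBB} proved that formal divisibility implies divisibility in a larger class, with weights $M_{pk}$ for some $p$. For non-quasianalytic classes, Thilliez \cite{T1} used flat functions to show that $x^2+y^{2a}$ can generate a non-closed ideal. Elkhadiri \cite{E} related the Noetherian property to Weierstrass division under additional hypotheses, and has announced non-Noetherian examples in quasianalytic systems larger than a single Denjoy--Carleman class.

Section~\ref{basic} contains the algebraic criterion. In Section~\ref{non} we construct an element of $A\setminus B$ when $M$ is not steady. In Section~\ref{division} we prove $B=A$ when $M$ is steady. Examples are given in Section~\ref{examples}.

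\section{Basic properties and the intersection domain}\label{basic}

We assume Setting~\ref{set} throughout.

\begin{remarks}\label{facts}
The following facts are standard; see \cite[Section~4]{BM} and \cite[Section~1]{T2}.
\begin{enumerate}
\item The ring $B_n$ is local, and the map $u\mapsto\widehat u$ is injective.
\item The class is closed under partial derivatives and composition, and satisfies the implicit function theorem.
\item If a coordinate $x_i$ divides $\widehat u$, then it divides $u$ in $B_n$.
\item The maximal ideal $\m$ of $B_n$ is generated by the coordinates, and $B_n/\m^k$ is the corresponding quotient of $\R[[x_1,\dots,x_n]]$ for every $k$.
\end{enumerate}
\end{remarks}

\begin{example}\label{one}
In one variable, every nonzero germ is a power of $x$ times a unit, by Remarks~\ref{facts}. Hence $B_1$ is a discrete valuation ring. Expansion in powers of $y$ gives inclusions
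\[
B_1[y]\ \subseteq\ B\ \subseteq\ B_1[[y]]\ \subseteq\ \R[[x,y]].
\]
The ring $B_1[[y]]$ is a two-dimensional regular local ring.
\end{example}

\subheading{The Noetherian criterion.}

The next result is the analogue of \cite[Theorem~4.2(6)]{HRW}. It can be deduced from Valabrega's theorem \cite{V} on intersection domains. We give a direct proof.

\begin{proposition}\label{criterion}
The following are equivalent:
\begin{enumerate}
\item $B$ is Noetherian.
\item $g\R[[x,y]]\cap B=gB$ for every $g\in B$.
\item $B=A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Items 2 and 3 say the same thing. If $B$ is Noetherian, its completion $\R[[x,y]]$ is faithfully flat over it, and item 2 follows.

Assume item 2, and let $S:=B_1[[y]]$, a unique factorization domain. We first show that nonzero elements $f,g\in B$ have a greatest common divisor in $S$ that belongs to $B$. Write $f=wf'$ and $g=wg'$ with $f',g'$ relatively prime in $S$. Then $y^k=af'+bg'$ for some $k$ and some $a,b\in S$. Choose $a_0,b_0\in B_1[y]$ congruent to $a,b$ modulo $y^{k+1}$. Then
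\[
a_0f+b_0g=y^kwv
\]
for a unit $v$ of $S$. The left side lies in $B$, so $wv\in B$.

Let $I$ be a nonzero ideal of $B$, and let $f_1,\dots,f_r\in I$ be nonzero generators of $IS$. By the previous paragraph they have a greatest common divisor $w\in B$. By item 2 we have $I=wJ$ for an ideal $J$ of $B$. The elements $f_i/w$ of $J$ have no common factor in $S$, so they generate an ideal of $S$ containing some $\m^kS$. Hence
\[
\m^k\subseteq(f_1/w,\dots,f_r/w)B+\m^{k+1}.
\]
Since $\m^k$ is finitely generated, Nakayama's lemma gives $\m^k\subseteq J$. As $B/\m^k$ has finite length, $J$ and $I$ are finitely generated.
\end{proof}

\subheading{The counting function.}

We have $\mu_i\le s$ exactly when $i<N(s)$. Therefore
\begin{equation}\label{Mbound}
M_j\le M_m\,s^{j-m}\qquad\text{for }0\le m\le j\le N(s),
\end{equation}
and
\begin{equation}\label{H}
H(s):=\sup_{k\ge0}\frac{s^k}{M_k}=\frac{s^{N(s)}}{M_{N(s)}}\le s^{N(s)} .
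\end{equation}

\section{Principal ideals that are not contracted}\label{non}

\begin{setting}\label{set3}
Assume that $M$ is not steady. Thus there is $\gamma\in(0,1)$ such that, for every $C>1$, the inequality $N(Cs)<\exp(s^\gamma)N(s)$ holds for arbitrarily large $s$. Fix an integer $a\ge2$ with $1-1/a>\gamma$, and put $\varphi:=x^2+y^{2a}$. For a smooth function $u$ on $\R^2$, let
\[
\|u\|:=\sup_{\alpha}\ \sup_{\R^2}\ \frac{|\partial^\alpha u|}{\alpha!\,M_{|\alpha|}} .
\]
\end{setting}

We first show that division by $\varphi$ admits no estimate, even for entire functions.

\begin{lemma}\label{hump}
For every integer $m\ge1$ there are an entire function $q$ that is real on $\R^2$, a number $y_0\in(0,1/m)$, and an integer $k\ge1$ such that
\[
\|\varphi q\|\le2\qquad\text{and}\qquad|\partial_x^kq(0,y_0)|\ge m^{k+1}k!\,M_k .
\]
\end{lemma}

\begin{proof}
Put $D:=3m$, and take $s$ very large with $N(4Ds)<\exp(s^\gamma)N(s)$. Let $k$ be the even one of $N(s)-1$ and $N(s)$. Define
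\[
b:=\frac1{Ds},\qquad y_0:=b^{1/a},\qquad \rho:=\frac b4,\qquad \ell:=N(4Ds)\log(4Ds).
\]
By \eqref{H} we have $H(1/\rho)\le e^\ell$. Set
\[
S:=\exp\bigl(-k\,e^{s(y_0-y)}\bigr),\qquad E:=\exp\bigl(-16\,\ell\,\varphi/b^2\bigr),\qquad q:=\frac{S\,(1-E)}{H(s)\,\varphi}.
\]
The function $q$ is entire. Since $\cos1>1/2$, we have
\begin{equation}\label{Sbound}
|S|\le\exp\Bigl(-\frac k2\,e^{s(y_0-\re y)}\Bigr)\le1\qquad\text{if }|\im y|\le1/s .
\end{equation}
Cauchy's inequalities and \eqref{H} give $\|S\|\le H(s)$.

\begin{claim}\label{SE}
If $|\im x|\le\rho$ and $|\im y|\le\rho$, then $|SE|\le e^{-\ell}$.
\end{claim}

\noindent{\it Proof of Claim~\ref{SE}.} We have $\re x^2\ge-b^2/16$. Put $y_1:=2^{-1/a}y_0$, and note that $\rho/y_1\to0$ as $s\to\infty$.

Suppose $\re y\ge y_1$. Then the argument of $y$ is small, so $\re y^{2a}\ge y_1^{2a}/2=b^2/8$. Hence $\re\varphi\ge b^2/16$ and $|E|\le e^{-\ell}$, while $|S|\le1$.

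Suppose $\re y<y_1$. The number $\re y^{2a}$ can be negative only if $|y|\le C_a\rho$, with $C_a$ depending only on $a$. Hence $\re y^{2a}\ge-b^2/16$ for large $s$, and $|E|\le e^{2\ell}$. We have $s(y_0-y_1)=cs^{1-1/a}$ with $c>0$ independent of $s$. Since $N(s)\le2k$ and $\gamma<1-1/a$, for large $s$ we get
\[
3\ell\ \le\ 6k\exp(s^\gamma)\log(4Ds)\ \le\ \frac k2\exp(cs^{1-1/a}).
\]
So $|S|\le e^{-3\ell}$ by \eqref{Sbound}, and the claim follows.

\medskip

By Claim~\ref{SE} and Cauchy's inequalities, $\|SE\|\le e^{-\ell}H(1/\rho)\le1$. Since $H(s)\ge1$, we obtain $\|\varphi q\|\le2$.

On the line $y=y_0$ we have
\[
q(x,y_0)=\frac{e^{-k}}{H(s)}\Bigl(\frac1{x^2+b^2}-\frac{E(x,y_0)}{x^2+b^2}\Bigr).
\]
The coefficient of $x^k$ in the first fraction is $\pm b^{-k-2}$. On $|x|\le\rho$ the second fraction has modulus at most $2e^{-\ell}b^{-2}$. Its coefficient of $x^k$ therefore has modulus at most $2e^{-\ell}4^kb^{-k-2}$. This is at most $b^{-k-2}/2$, because $e^\ell\ge(4Ds)^k\ge4^{k+1}$. Finally $s^k/H(s)\ge M_k/s$ by \eqref{H} and the choice of $k$. Thus
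\[
\frac{|\partial_x^kq(0,y_0)|}{k!}\ \ge\ \frac{e^{-k}(Ds)^{k+2}}{2H(s)}\ \ge\ \frac{D^2s}{2}\Bigl(\frac De\Bigr)^kM_k\ \ge\ m^{k+1}M_k .\qedhere
\]
\end{proof}

We now build a series by successive corrections, as in \cite[Lemma~3.3]{HRW}. Each correction defeats one of countably many possible bounds, and is small enough to preserve the earlier choices.

\begin{theorem}\label{notclosed}
In Setting~\ref{set3} there is $f\in B$ with $\widehat f\in\varphi\R[[x,y]]$ and $f\notin\varphi B$.
\end{theorem}

\begin{proof}
We choose numbers $c_j>0$ and triples $(q_j,y_j,k_j)$ as in Lemma~\ref{hump}, by induction on $j\ge1$. Since $\varphi(0,y_i)\ne0$, there is $c_j\le2^{-j}$ such that every $u$ with $\|u\|\le2c_j$ satisfies
\[
|\partial_x^{k_i}(u/\varphi)(0,y_i)|\le2^{-j}\qquad\text{for all }i<j .
\]
The function $\sum_{i<j}c_iq_i$ is entire. So there is $R_j$ such that its $k$-th derivative in $x$ is bounded by $R_jk!$ on $[-1,1]^2$, for every $k$. Apply Lemma~\ref{hump} with an integer $m\ge j$ such that $c_jm\ge j+R_j+1$, and call the result $(q_j,y_j,k_j)$.

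The series $f:=\sum_jc_j\varphi q_j$ converges in the norm $\|\cdot\|$, so $f\in B$. For each $r$, the image of $\varphi\R[[x,y]]$ in the finite-dimensional space $\R[[x,y]]/(x,y)^r$ is a closed subspace. It contains the images of the partial sums, hence that of $\widehat f$. By Krull's intersection theorem, $\varphi$ divides $\widehat f$.

With $k=k_j$, our choices give
\[
|\partial_x^k(f/\varphi)(0,y_j)|\ \ge\ c_jm^{k+1}k!\,M_k-R_jk!-1\ \ge\ j^{k+1}k!\,M_k .
\]
Since $y_j\to0$, no element of $B$ agrees with $f/\varphi$ away from the origin.
\end{proof}

\section{Division for steady sequences}\label{division}

In this section $M$ is steady. We replace germs by Taylor polynomials whose degree is adapted to a scale $\delta$, in the spirit of Dyn'kin's almost analytic extensions \cite{D}. Formal divisibility makes certain residues very small near the origin. A chain of three circles inequalities then carries this smallness along the complex zeros of the divisor. Steadiness is what pays for the loss along the chain.

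\subheading{Negligible errors.}

A function $\eps(\delta)\ge0$ is \emph{negligible} if there is $c>0$ such that $\eps(\delta)\le\exp(-N(c/\delta))$ for all small $\delta>0$.

\begin{lemma}\label{negl}
Let $\eps$ be negligible.
\begin{enumerate}
\item If $K\ge0$, $\gamma\in(0,1)$ and $\theta(\delta)\ge\exp(-\delta^{-\gamma})$, then $\delta^{-K}\eps^\theta$ is negligible. In particular, finite sums of negligible functions are negligible.
\item There is $C$ such that $\eps(\delta)\delta^{-k}\le C^{k+1}M_k\,\delta$ for all $k\ge0$ and all small $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For item 1, choose $\gamma'\in(\gamma,1)$, let $C_0$ be the constant of Definition~\ref{steady} for $\gamma'$, and put $s:=c/(C_0\delta)$. For small $\delta$,
\[
\theta N(c/\delta)\ \ge\ \exp(s^{\gamma'}-\delta^{-\gamma})N(s)\ \ge\ N(s)+K\log(1/\delta).
\]
Hence $\delta^{-K}\eps^\theta\le\exp(-N(s))$.

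For item 2, use the same notation with $\gamma'=1/2$. For small $\delta$ we have $\eps\le\exp(-e^{\sqrt s}N(s))\le s^{-N(s)-1}$. By \eqref{H}, $s^k\le s^{N(s)}M_k$. So we may take $C=C_0/c$.
\end{proof}

We use the maximum norm on $\C^2$. Given $\Lambda>0$, put $k(\delta):=N(1/(\Lambda\delta))$. For $u\in B$ and $p\in\R^2$ near $0$, let $u_{p,\delta}$ be the Taylor polynomial of $u$ at $p$ of degree less than $k(\delta)$. By Lemma~\ref{negl}, the functions $2^{-k(\delta)}$ and $2^{-k(2\delta)}$ are negligible.

\begin{lemma}\label{taylor}
Let $u\in B$ and $L,m\ge1$, and let $\Lambda$ be sufficiently large. The following hold uniformly for real $p$ near $0$, small $\delta$, and $z\in\C^2$ with $|z-p|\le L\delta$.
\begin{enumerate}
\item $u_{p,\delta}(z)=O(1)$ and $u_{p,\delta}(z)-u_{p,2\delta}(z)=O(2^{-k(2\delta)})$.
\item If $p'$ is real and $|p'-p|\le L\delta$, then $u_{p,\delta}(z)-u_{p',\delta}(z)=O(2^{-k(\delta)})$.
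\item If $T$ is the Taylor polynomial of $u$ at $0$ of degree less than $m$, then $u_{p,\delta}(z)-T(z)=O\bigl((|p|+|z-p|)^m\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C,R$ be as in Setting~\ref{set}, and take $\Lambda\ge8RL$. By \eqref{Mbound}, the part of $u_{p,\delta}(z)$ of degree $j$ in $z-p$ has modulus at most $C(j+1)8^{-j}$. This gives item~1. For $j\ge m$ that part also has modulus at most $CM_m(R|z-p|)^m(j+1)8^{m-j}$. So the terms of degree at least $m$ contribute $O(|z-p|^m)$.

The derivative, with respect to the $i$-th coordinate of the base point $p$, of the Taylor polynomial of degree less than $k$ is
\[
\sum_{|\alpha|=k-1}\partial_i\partial^\alpha u(p)\,\frac{(z-p)^\alpha}{\alpha!}.
\]
Its modulus is at most $Ck^2R^kM_k|z-p|^{k-1}$. Integrating from $p$ to $p'$ with $k=k(\delta)$ and using \eqref{Mbound} gives the bound $Ck^24^{-k}$, which proves item~2. Integrating from $0$ to $p$ with $k=m$ finishes the proof of item~3.
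\end{proof}

\subheading{Divisors with no real branch.}

\begin{setting}\label{set4}
Write the variables as $(x,t)$. Let $f,g\in B$ be such that $\widehat g$ divides $\widehat f$ and
\[
\widehat g=\text{unit}\cdot\prod_{\nu}(x-\xi_\nu(t))^{e_\nu}\qquad\text{in }\C[[x,t]],
\]
where the $\xi_\nu\in t\C[[t]]$ are distinct and none lies in $\R[[t]]$. Put $d:=\sum e_\nu$.
\end{setting}

\begin{proposition}\label{nonreal}
In Setting~\ref{set4} there is $C$ such that, at all real points near $0$ with $t\ne0$, we have $g\ne0$ and
\[
|\partial_x^n(f/g)|\le C^{n+1}n!\,M_n\qquad\text{for all }n\ge0 .
\]
\end{proposition}

\begin{proof}
If $d=0$, then $g$ is a unit. Assume $d\ge1$. Let $a_\nu$ be the degree of the first non-real coefficient of $\xi_\nu$. Fix an integer $K$ greater than every $a_\nu$ and greater than the order of every difference $\xi_\nu-\xi_{\nu'}$ with $\nu\ne\nu'$. Let $\sigma_\nu$ be the truncation of $\xi_\nu$ through degree $K$. For small complex $t\ne0$ the disks
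\[
D_\nu(t):=\{x\in\C:\ |x-\sigma_\nu(t)|\le|t|^K\}
\]
are pairwise disjoint. For small real $t$, the number $|\im\sigma_\nu(t)|$ is comparable to $|t|^{a_\nu}$.

Below, each Taylor polynomial is evaluated within $O(\delta)$ of its base point, and base points are compared at distance $O(\delta)$. The constants in these distances depend only on $K$ and the $\sigma_\nu$. Let $L$ exceed all of them, and choose $\Lambda$ so that Lemma~\ref{taylor} applies to $f$ and $g$. Write $F_p:=f_{p,\delta}$, $G_p:=g_{p,\delta}$ and $k:=k(\delta)$. All points lie in a small fixed neighborhood of $0$, and $\delta$ is smaller than a fixed bound. Constants and negligible functions are independent of the points involved.

\begin{claim}\label{lower}
Let $z=(x,t)$ with $t\ne0$ and $x$ in the interior of no $D_\nu(t)$. Let $p$ be real with $|z-p|\le L\delta$, and assume $p=0$ or $|z|\ge\delta$. Then, for constants $c,c'>0$,
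\[
|G_p(z)|\ \ge\ c\prod_\nu|x-\sigma_\nu(t)|^{e_\nu}\ \ge\ c'|z|^{Kd}.
\]
\end{claim}

\noindent{\it Proof of Claim~\ref{lower}.} The number $|x-\sigma_\nu(t)|$ is at least $|t|^K$ and at least $|x|-O(|t|)$. So it is at least a constant times $|z|^K$, which gives the second inequality. Put $m:=Kd+1$. In both cases $|p|+|z-p|=O(|z|)$. By Lemma~\ref{taylor}(3),
\[
G_p(z)=U(z)\prod_\nu(x-\xi_\nu^*(t))^{e_\nu}+O(|z|^m),
\]
where $U$ and $\xi_\nu^*$ are the truncations below degree $m$ of the unit and of $\xi_\nu$. We have $U(0)\ne0$ and $\xi_\nu^*-\sigma_\nu=O(|t|^{K+1})$. The first inequality follows.

\medskip

For each $\nu$ and each integer $j\ge0$, consider the residue
\[
\Psi_{p}(t)=\Psi_{p,\nu,j}(t):=\frac1{2\pi i}\int_{|\lambda|=1}\lambda^j\,\frac{F_p}{G_p}\bigl(\sigma_\nu(t)+t^K\lambda,\ t\bigr)\,d\lambda .
\]
It is holomorphic in $t$ wherever Claim~\ref{lower} applies on the path of integration.

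\begin{claim}\label{chain}
Fix $L'\ge1$. There is a negligible $\eps$, independent of $j$, with the following property. If $t_0\ne0$ and $p$ are real, $|p-(\sigma_\nu(t_0),t_0)|\le L'\delta$, and either $p=0$ or $|t_0|\ge\delta$, then $|\Psi_{p,\nu,j}(t_0)|\le\eps(\delta)$.
\end{claim}

\noindent{\it Proof of Claim~\ref{chain}.} Write $\sigma=\sigma_\nu$ and $a=a_\nu$. Put $\eta:=2^{-k}$ and $\Gamma:=C_1\delta^{-2Kd}$, with $C_1$ a large constant. Suppose that $|t|\ge\delta$, that $|p-p'|\le L\delta$, and that the path of integration lies within $L\delta$ of $p$ and of $p'$. Then Claim~\ref{lower} and Lemma~\ref{taylor} give
\begin{equation}\label{compare}
|\Psi_p(t)|\le\Gamma\qquad\text{and}\qquad|\Psi_p(t)-\Psi_{p'}(t)|\le\Gamma\eta .
\end{equation}

We start at the base point $0$. Let $Q$ be the truncation of $\widehat f/\widehat g$ below degree $k$. The polynomial $F_0-G_0Q$ has no terms of degree less than $k$. By Claim~\ref{lower}, $F_0/G_0=Q+O(|t|^{k-Kd})$ on the path of integration, as $t\to0$ with $\delta$ fixed. The polynomial $Q$ contributes nothing to the integral. Hence $\Psi_0$ is holomorphic on $|t|\le10\delta$ and vanishes at $0$ to order at least $k-Kd$. It is $O(\delta^{-Kd})$ on $|t|=10\delta$, so the Schwarz lemma gives
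\begin{equation}\label{start}
|\Psi_0(t)|\le\Gamma\eta\qquad\text{for }|t|\le5\delta .
\end{equation}
If $|t_0|\le5\delta$, the claim follows from \eqref{compare} and \eqref{start}.

Suppose $t_0>5\delta$. The case $t_0<-5\delta$ is symmetric. Since $p$ is real, $|\im\sigma(t_0)|\le L'\delta$, and so $t_0^a=O(\delta)$. For $0\le i\le I$ put
\[
\tau_i:=(4+i)\delta\qquad\text{and}\qquad p_i:=(\re\sigma(\tau_i),\tau_i),
\]
where $I$ is defined by $\tau_I\le t_0<\tau_I+\delta$. Then $I=O(\delta^{1/a-1})$. If $|t-\tau_i|\le3\delta$, then $|t|\ge\delta$, $|t|^K=O(\delta)$ and $\sigma(t)-\re\sigma(\tau_i)=O(\delta)$. Thus $\Psi_{p_i}$ is holomorphic and bounded by $\Gamma$ on this disk. Let
\[
b_i:=\Gamma^{-1}\max_{|t-\tau_i|\le\delta}|\Psi_{p_i}(t)| .
\]
By \eqref{compare} and \eqref{start}, $b_0\le2\eta$. Since $\log(3/2)/\log3>1/3$, Hadamard's three circles theorem gives $|\Psi_{p_i}|\le\Gamma b_i^{1/3}$ on $|t-\tau_i|\le2\delta$. By \eqref{compare},
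\[
b_{i+1}\le b_i^{1/3}+\eta,\qquad\text{and hence}\qquad b_i\le4\eta^{3^{-i}}
\]
by induction. With $\gamma:=1-1/(2a)$, we have $3^{-I}\ge\exp(-\delta^{-\gamma})$ for small $\delta$. Finally $|\Psi_p(t_0)|\le\Gamma(b_I+\eta)$ by \eqref{compare}. Lemma~\ref{negl}(1) shows that this is bounded by a negligible function, as required.

\medskip

Now fix a real point $p=(x_0,t_0)$ with $t_0\ne0$. We regard all polynomials as functions of $x$ on the line $t=t_0$.

\begin{claim}\label{local}
There are a negligible $\eps$ and $c>0$, independent of $p$, such that for each small $\delta$ there are $r'\in[\delta,2\delta]$ and a function $q_\delta$ holomorphic on $|x-x_0|\le2\delta$ with
\begin{enumerate}
\item $q_\delta=O(\delta^{-d})$,
\item $|F_p-q_\delta G_p|\le\eps(\delta)$ on $|x-x_0|\le r'$, and
\item $|G_p|\ge c\delta^d$ on $|x-x_0|=r'$.
\end{enumerate}
Moreover, $g(p)\ne0$, and $q_\delta=F_p/G_p$ once $\delta$ is sufficiently small in terms of $p$.
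\end{claim}

\noindent{\it Proof of Claim~\ref{local}.} Choose $L_0\ge1$ such that $|x|\le L_0|t|$ on every $D_\nu(t)$. Put $p^*:=0$ if $|p|\le(L_0+5)\delta$, and $p^*:=p$ otherwise. Write $F:=F_{p^*}$ and $G:=G_{p^*}$, and let $\Delta$ be the disk $|x-x_0|\le4\delta$. If $p^*\ne0$, then $|(x,t_0)|\ge\delta$ for $x\in\Delta$. So Claim~\ref{lower} applies to $G$ on $\Delta$ in both cases.

Suppose that $D_\nu(t_0)$ meets $\Delta$. Then $|\im\sigma_\nu(t_0)|\le4\delta+|t_0|^K$. Hence $|t_0|^{a_\nu}=O(\delta)$, and the radius $|t_0|^K$ is $o(\delta)$, uniformly in $p$. If $|t_0|<\delta$, then $|p|\le(L_0+4)\delta$, so $p^*=0$. Therefore Claim~\ref{chain} applies to $p^*$ and $\nu$, with $L'=L_0+10$.

Choose $r\in[3\delta,4\delta]$ and $r'\in[\delta,2\delta]$ so that the circles about $x_0$ with these radii stay at distance at least $\delta/(4d)$ from every $\sigma_\nu(t_0)$. These circles miss all the disks $D_\nu(t_0)$. By Claim~\ref{lower}, $|G|\ge c\delta^d$ on both circles, and the zeros of $G$ in $\Delta$ lie inside the disks. Define
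\[
q_\delta(x):=\frac1{2\pi i}\int_{|\zeta-x_0|=r}\frac{F(\zeta)}{G(\zeta)}\,\frac{d\zeta}{\zeta-x}.
\]
Item 1 is clear. For $|x-x_0|=r'$, the residue theorem and a geometric series give
\[
\frac{F(x)}{G(x)}-q_\delta(x)=\sum_\nu\ \sum_{j\ge0}\Bigl(\frac{t_0^K}{x-\sigma_\nu(t_0)}\Bigr)^{j+1}\Psi_{p^*,\nu,j}(t_0),
\]
where $\nu$ runs over the disks inside the circle of radius $r$. The ratio in parentheses has modulus at most $1/2$. By Claim~\ref{chain} and the maximum principle, $F-q_\delta G$ is negligible on $|x-x_0|\le r'$. Lemma~\ref{taylor}(2) allows us to replace $p^*$ by $p$, which gives items 2 and 3.

The disks $D_\nu(t_0)$ miss the real axis. So, once $\delta$ is small in terms of $p$, they miss $\Delta$ and $p^*=p$. Then $G_p$ has no zero on $\Delta$, and the last assertion follows.

\medskip

We finish the proof of the proposition by comparing consecutive scales. Restoring $\delta$ to the notation, we have
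\begin{multline*}
(q_\delta-q_{2\delta})g_{p,\delta}=(q_\delta g_{p,\delta}-f_{p,\delta})+(f_{p,\delta}-f_{p,2\delta})\\
+(f_{p,2\delta}-q_{2\delta}g_{p,2\delta})+q_{2\delta}(g_{p,2\delta}-g_{p,\delta}).
\end{multline*}
On the circle $|x-x_0|=r'$ belonging to $\delta$, all four terms are negligible, by Claim~\ref{local} and Lemma~\ref{taylor}(1). By Claim~\ref{local}(3) and the maximum principle, there is a negligible $\eps'$ with $|q_\delta-q_{2\delta}|\le\eps'(\delta)$ on $|x-x_0|\le\delta$.

Let $\delta_i:=2^{-i}\delta_0$, with $\delta_0$ small and independent of $p$. Given $n$, for large $i$ the $n$-th Taylor coefficient of $q_{\delta_i}$ at $x_0$ equals $\partial_x^n(f/g)(p)/n!$. Cauchy's inequalities and Lemma~\ref{negl}(2) now yield
\[
\frac{|\partial_x^n(f/g)(p)|}{n!}\ \le\ O(\delta_0^{-d-n})+\sum_{i\ge1}\eps'(\delta_i)\,\delta_i^{-n}\ \le\ C^{n+1}M_n
\]
for a suitable $C$.
\end{proof}

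\subheading{Arbitrary divisors.}

Real branches can be divided out exactly. The next lemma is a standard consequence of Remarks~\ref{facts}.

\begin{lemma}\label{real}
Let $0\ne g\in B$, in variables $(x,t)$, and let $\xi\in t\R[[t]]$ be a root of $\widehat g$ of multiplicity $e\ge1$. Then $\xi\in B_1$. If $u\in B$ and $(x-\xi)^e$ divides $\widehat u$, then it divides $u$ in $B$.
\end{lemma}

\begin{proof}
The series $\xi$ is a simple root of $\widehat h$, where $h:=\partial_x^{e-1}g$. Let $b$ be the order of $\partial_x\widehat h(\xi(t),t)$. Write $\xi=\sigma+t^{b+1}\xi'$ with $\sigma$ a polynomial and $\xi'(0)=0$. Expansion about $\xi$ gives
\[
\widehat h(\sigma+t^{b+1}x',t)=t^{2b+1}(x'-\xi')\cdot\text{unit}.
\]
Thus $t^{-2b-1}h(\sigma+t^{b+1}x',t)$ is a germ of the class, and the implicit function theorem gives $\xi'\in B_1$. For the last assertion, use $x-\xi(t)$ as a coordinate.
\end{proof}

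\begin{theorem}\label{divide}
Assume that $M$ is steady. If $f,g\in B$, $g\ne0$, and $\widehat g$ divides $\widehat f$, then $g$ divides $f$ in $B$.
\end{theorem}

\begin{proof}
Let $d$ be the order of $\widehat g$. We may assume $d\ge1$. Let $Z$ be the real zero set of $g$, and put $q:=f/g$ off $Z$. For $m\ge1$, let $\Theta_m$ be the set of unit vectors $v\in\R^2$ such that
\[
|\partial_v^kq(p)|\le m^{k+1}k!\,M_k\qquad\text{for all }k\ge0\text{ and all }p\notin Z\text{ with }|p|<1/m .
\]
Each $\Theta_m$ is closed.

Suppose that the initial form of $\widehat g$ does not vanish at $v$. We show that $v$ lies in some $\Theta_m$. Choose linear coordinates with $\partial_v=\partial_x$. By formal Weierstrass preparation and the Newton--Puiseux theorem, each of the two series $\widehat g(x,\pm t^{d!})$ is a unit times a product of factors $x-\xi(t)$ with $\xi\in t\C[[t]]$. Use Lemma~\ref{real} to divide $f(x,\pm t^{d!})$ and $g(x,\pm t^{d!})$ by all the real factors. The resulting pair is as in Setting~\ref{set4}. The substitution does not affect derivatives in $x$. So Proposition~\ref{nonreal} gives the required bound at points near $0$ outside $Z$ with $y\ne0$, and continuity gives it when $y=0$.

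By Baire's theorem, some $\Theta_m$ contains an arc. The function
\[
v\ \longmapsto\ \frac{\partial_v^kq(p)}{k!}=\sum_{|\alpha|=k}\frac{\partial^\alpha q(p)}{\alpha!}\,v^\alpha
\]
is a binary form of degree $k$. By Lagrange interpolation at equally spaced points, the coefficients of such a form are at most $C^{k+1}$ times its maximum on the arc, with $C$ depending only on the arc. Hence, for another constant $C$,
\begin{equation}\label{allbounds}
|\partial^\alpha q|\le C^{|\alpha|+1}\alpha!\,M_{|\alpha|}\qquad\text{near }0\text{, off }Z .
\end{equation}

It remains to extend $q$ across $Z$. Choose linear coordinates in which $\partial_x^dg$ and $\partial_y^dg$ vanish nowhere on a small square about $0$. By Rolle's theorem, $Z$ meets each horizontal or vertical segment of the square in at most $d$ points. Also, the Taylor series $T_pg$ of $g$ is nonzero at each point $p$ of the square.

Let $p_i\to p$ with $p_i\notin Z$. By \eqref{allbounds}, each coefficient of $T_{p_i}q$ stays bounded. Every coefficientwise limit $Q$ of a subsequence satisfies $Q\cdot T_pg=T_pf$, and this equation determines $Q$. Thus every $\partial^\alpha q$ extends continuously to the square. Integration along horizontal and vertical segments shows that these extensions are the derivatives of the extension of $q$. So $q\in B$ by \eqref{allbounds}, and $f=gq$.
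\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Proposition~\ref{criterion} gives $(1)\Leftrightarrow(2)\Rightarrow(3)$. Theorem~\ref{notclosed} gives $(3)\Rightarrow(4)$, and Theorem~\ref{divide} gives $(4)\Rightarrow(2)$. For $n\ge2$, restriction to a coordinate plane maps $B_n$ onto $B_2$. Hence $B_n$ is not Noetherian if $B_2$ is not.
\end{proof}

\section{Consequences and examples}\label{examples}

\begin{corollary}\label{excellent}
If $M$ is steady, then $B_2$ is an excellent Henselian regular local ring of dimension two. In particular, it is a unique factorization domain and has the Artin approximation property.
\end{corollary}

\begin{proof}
The ring is Noetherian with completion $\R[[x,y]]$, so it is regular of dimension two. It is Henselian by the implicit function theorem. A regular local $\R$-algebra with residue field $\R$ is excellent if it has $\R$-derivations dual to a regular system of parameters \cite[Theorem~102]{Mat}. This applies to $\partial_x$ and $\partial_y$. Excellent Henselian local rings containing $\mathbb Q$ have the approximation property \cite{Ro}.
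\end{proof}

\begin{example}\label{denjoy}
{\bf The classes of Denjoy.} Let $\log_j$ denote the $j$-fold iterated logarithm. Fix $r\ge1$, and suppose that $\mu_k=\log k\cdot\log_2k\cdots\log_rk$ for large $k$. Then
\[
\log N(s)\ \sim\ \frac{s}{\log s\cdots\log_{r-1}s},
\]
where the denominator is $1$ if $r=1$. The difference $\log N(2s)-\log N(s)$ has the same asymptotic behavior, so it eventually exceeds $s^\gamma$ for every $\gamma<1$. Thus $M$ is steady and $B_2$ is Noetherian.
\end{example}

Neither behavior can be ruled out by taking the class close to the analytic one.

\begin{theorem}\label{both}
Every class as in Setting~\ref{set} contains a class as in Setting~\ref{set} for which $B_n$ is not Noetherian for any $n\ge2$. It also contains one for which $B_2$ is Noetherian.
\end{theorem}

\begin{proof}
Any nondecreasing unbounded sequence with $1\le\mu'_k\le\mu_k$ satisfies Setting~\ref{set} and defines a subclass. Let $N'$ denote its counting function.

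For the first assertion, let $\mu'_k$ be the largest factorial not exceeding $\mu_k$. Then $N'(Cj!)=N'(j!)$ whenever $1<C\le j$. So the sequence is not steady, and Theorem~\ref{main} applies.

For the second, choose integers $0=k_0<k_1<\cdots$ such that $\mu_{k_j}\ge2^j$ and $k_{j+1}\ge\exp(2^{j+1})k_j$. Put $\mu'_k:=2^j$ for $k_j\le k<k_{j+1}$. Then $N'(2s)\ge e^sN'(s)$ for all $s\ge1$, so the sequence is steady.
\end{proof}

The common additional hypothesis of moderate growth, $\sup_k\mu_{2k}/\mu_k<\infty$, does not force the Noetherian property.

\begin{example}\label{moderate}
For $j\ge1$ let $k_j:=\lceil e^{(j+1)!}\rceil$. Put $\mu_k:=1$ for $k\le k_1$, and
\[
\mu_k:=\begin{cases} j!\,k/k_j&\text{if }k_j\le k\le(j+1)k_j,\\ (j+1)!&\text{if }(j+1)k_j\le k\le k_{j+1}.\end{cases}
\]
Then $\mu_k\le\log k$ for $k\ge k_1$, so Setting~\ref{set} holds. The ratio $\mu_k/k$ is nonincreasing, so $\mu_{2k}\le2\mu_k$. For $1<C\le j$ we have $N(Cj!)\le CN(j!)$. Hence $M$ is not steady, and $B_n$ is not Noetherian for $n\ge2$. In Setting~\ref{set3} we may take any $\gamma\in(0,1/2)$ and $a=2$. So the ideal $(x^2+y^4)B$ is not contracted from $\R[[x,y]]$.
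\end{example}

Proposition~\ref{criterion} is special to dimension two, and one part of Question~\ref{mainQ} remains.

\begin{question}
If $M$ is steady, is $B_n$ Noetherian for $n\ge3$?
\end{question}

\end{document}
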